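\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Lip}{\mathrm{Lip}_0}
\newcommand{\ep}{\varepsilon}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Reflexivity, quotients and cotype in the classification of Lipschitz-free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be Banach spaces. We study how much of $X$ can be recovered from the isomorphism class of its Lipschitz-free space $\F(X)$. There are three main results.
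\begin{enumerate}
\item If $\F(X)$ embeds linearly into $\F(Y)$, then reflexivity passes from $Y$ to $X$, and so does every matrix inequality between $\ell_p$-sums. This covers superreflexivity, UMD and type.
\item If $Y$ is separable and has the bounded approximation property, we compute, up to a constant, how well the free space of a finite-dimensional ball is complemented in $\F(Y)$. We deduce a Ribe-type theorem for the duals, and that $\F(c_0)$ is not Pe\l czy\'nski's universal space.
\item We characterise the $c_0$-sums of finite-dimensional spaces whose free space is isomorphic to $\F(c_0)$. We also show that $\F(X)$ does not determine the cotype of $X$, even for reflexive $X$.
\end{enumerate}
\end{abstract}

\section{Introduction}

This paper deals with one question: which properties of a Banach space $X$ can be read from $\F(X)$, regarded only as a Banach space up to isomorphism? Lipschitz isomorphic spaces have isomorphic free spaces, but not conversely, so the question goes beyond the Lipschitz classification. We prove that reflexivity and a large class of local properties can be read from $\F(X)$, and that cotype cannot. The reason for the difference is that free spaces see the \emph{quotients} of $X$.

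\subsection{Motivation and background}

Medina and Rueda Zoca \cite{mr} proved that $\Lip(M,V)$ has the Daugavet property for every complete length space $M$ and every non-zero Banach space $V$. In particular, both $\F(X)$ and $L(\F(X),\F(Y))=\Lip(X,\F(Y))$ have it for all non-zero $X$ and $Y$. So this part of the geometry of free spaces ignores the underlying Banach space. The usual isomorphic invariants do no better: $\F(X)$ contains $L_1$, so it is never reflexive, has trivial type and fails the Radon--Nikod\'ym property.

The last fact is the main obstacle. The classical proof that Lipschitz embeddings respect reflexivity and local structure is by differentiation \cite{hm}. An operator $\F(X)\to\F(Y)$ is a Lipschitz map $X\to\F(Y)$, and such a map may be nowhere differentiable.

Some invariants are known. Godefroy and Kalton \cite{gk} showed that $\F(X)$ has the bounded approximation property (BAP) exactly when $X$ does. Naor and Schechtman \cite{ns} showed that $\F(\R^2)$ does not embed into $\F(\R)$. The free space of a superreflexive space is weakly sequentially complete \cite{kp,anpp}, which separates it from $\F(c_0)$. Recently C\'uth and Kalenda \cite{ck} singled out the separable Hilbertian spaces by the complementation of $\F(X)$ in its bidual. In the other direction, Dutrieux and Ferenczi \cite{df} proved that $\F(C(K))\simeq\F(c_0)$ for every infinite compact metric space $K$.

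For a real $M\times N$ matrix $a$, let $\|a\|_{p,X}$ be its norm as an operator from $\ell_p^N(X)$ to $\ell_p^M(X)$. Our first result is the following.

\begin{Theorem}\label{A}
Let $X$ and $Y$ be Banach spaces such that $\F(X)$ is isomorphic to a subspace of $\F(Y)$.
\begin{enumerate}
\item If $Y$ is reflexive, then $X$ is reflexive.
\item For every $1\le p<\infty$ there is $C$ such that $\|a\|_{p,X}\le C\|a\|_{p,Y}$ for every matrix $a$.
\end{enumerate}
\end{Theorem}

Hence $X$ is superreflexive, UMD, of type $p$ or Hilbertian whenever $Y$ is (Corollary \ref{props}). For complemented embeddings, the Hilbertian case also follows from \cite{ck}.

For complemented embeddings we can say exactly what happens in finite dimensions. Let $\gamma(V,V')$ be the infimum of $\|T\|\|P\|$ over all operators $T:V\to V'$ and $P:V'\to V$ with $PT=I$. For a surjective operator $U:Y\to E$ put $|v|_U=\inf\{\|y\|:Uy=v\}$. Let $\sigma(E,Y)$ be the infimum of those $C$ for which there are finitely many surjections $U_i:Y\to E$ with $\|U_i\|\le1$, and weights $\nu_i\ge0$ with $\sum\nu_i=1$, such that
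\[
\sum_i\nu_i|v|_{U_i}\le C\|v\|\qquad(v\in E).
\]
Thus $\sigma(E,Y)$ measures how far $E$ is from being a quotient of $Y$ on average. As usual, $\inf\emptyset=\infty$.

\begin{Theorem}\label{B}
Let $Y\ne\{0\}$ be a separable Banach space with the BAP. There is $K>0$ such that every non-zero finite-dimensional normed space $E$ satisfies
\[
K^{-1}\sigma(E,Y)\le\gamma\big(\F(B_E),\F(Y)\big)\le12\,\sigma(E,Y).
\]
Consequently, if $\F(X)$ is isomorphic to a complemented subspace of $\F(Y)$, then $X^*$ is crudely finitely representable in $\ell_p(Y^*)$ for every $1\le p<\infty$.
\end{Theorem}

The last assertion should be compared with Ribe's theorem \cite{ribe} and with its dual version for uniform quotients \cite{bjlps}. It implies that $\F(c_0)$, although it contains every separable Banach space, is not Pe\l czy\'nski's complementably universal space (Corollary \ref{pel}).

The appearance of quotients is not a defect of the method. They produce new isomorphisms.

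\begin{Theorem}\label{C}
\begin{enumerate}
\item Let $(E_n)$ be non-zero finite-dimensional spaces. Then $\F((\sum E_n)_{c_0})\simeq\F(c_0)$ if and only if the spaces $E_n^*$ embed uniformly into $L_1$.
\item Let $1\le p<\infty$ and $Y_p=(\sum\ell_1^n)_{\ell_p}$. Then
\[
\F(Y_p)\simeq\F\big(Y_p\oplus(\textstyle\sum\ell_\infty^n)_{\ell_p}\big).
\]
\end{enumerate}
\end{Theorem}

By (1), $\F((\sum\ell_q^n)_{c_0})\simeq\F(c_0)$ exactly when $2\le q\le\infty$. By (2), a space of cotype $2$ and a space with no finite cotype can have isomorphic free spaces. The first space is $\ell_1$ for $p=1$, and both are reflexive for $p=2$. So Ribe's theorem in its original form fails for free spaces.

Our main tool is a substitute for the derivative of an operator between free spaces (Section \ref{sdiff}). It borrows from several sources. Averaging over a Hilbert cube comes from \cite{gk}. The tightness argument of Lemma \ref{tight} follows Kalton \cite[Lemma 4.5]{kal} and \cite{anpp}. Localisation by smooth multipliers is in the spirit of Bourgain \cite{bou} and of \cite{kp}, and Lemma \ref{curl} is a div--curl argument in the sense of \cite{tar}. From \cite{mr} we use a cut-off of the identity whose Lipschitz constant does not depend on the space. In the constructions, averaging along a kernel goes back to Lindenstrauss \cite{lin}, and uniform measures on cosets were used by Khot and Naor \cite{kn}. Truncations of $\ell_1$ and cones over it were embedded into $L_1$ by Mendel and Naor \cite{mn}.

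\subsection{Terminology}

All spaces are real. For a pointed metric space $M$, $\Lip(M,E)$ is the space of Lipschitz maps $M\to E$ vanishing at the base point $0$, and $\Lip(M)=\Lip(M,\R)$. The free space $\F(M)$ is the closed span of the evaluations $\delta(x)$ in $\Lip(M)^*$, and $\F(M)^*=\Lip(M)$. A map in $\Lip(M,V)$ extends to an operator $\F(M)\to V$ of the same norm.

We write $\|g\|$ for the Lipschitz constant of $g$. Constants are ignored in the duality, that is, $\langle g,\mu\rangle=\langle g-g(0),\mu\rangle$. If $g_k\to g$ pointwise and $\sup\|g_k\|<\infty$, then $\langle g_k,\mu\rangle\to\langle g,\mu\rangle$ for every $\mu\in\F(M)$.

Kaufmann \cite[Section 3]{kau} proved that, for every Banach space $X$,
\begin{equation}\label{kau}
\F(X)\simeq\F(B_X)\simeq\ell_1(\F(X)).
\end{equation}
By Pe\l czy\'nski's decomposition method, $\F(X)\simeq\F(Y)$ as soon as each is isomorphic to a complemented subspace of the other.

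A space $V$ is \emph{crudely finitely representable} in $V'$ if its finite-dimensional subspaces embed into $V'$ with uniformly bounded distortion.

\section{Lipschitz maps on balls}

We begin with two elementary facts.

\begin{lemma}\label{disj}
Let $h_1,\dots,h_n$ be $L$-Lipschitz maps from a convex set into a Banach space. If the sets $\{h_i\ne0\}$ are pairwise disjoint, then $\sum h_i$ is $L$-Lipschitz.
\end{lemma}

\begin{proof}
Only pairs $y,y'$ with $h_i(y)\neq0\ne h_k(y')$ and $i\ne k$ need attention. By connectedness, some $z\in[y,y']$ has $h_i(z)=h_k(z)=0$. Then $\|h_i(y)-h_k(y')\|\le L\|y-z\|+L\|z-y'\|=L\|y-y'\|$.
\end{proof}

\begin{lemma}[{\cite[Proposition 2.5]{mr}}]\label{cut}
On any Banach space $V$, the map $\varphi_V(x)=\min\{1,(2-\|x\|)^+\}\,x$ is $2$-Lipschitz. It takes values in $B_V$, is the identity on $B_V$ and vanishes outside $2B_V$.
\end{lemma}

We also use that radial retractions onto balls are $2$-Lipschitz.

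Now fix a separable Banach space $Y$. If $Y$ has the BAP, fix bounded finite-rank operators $R_k\to I$ pointwise, with $\sup\|R_k\|<\infty$. Let $W\subset Y^*$ be a separable closed subspace containing a $1$-norming sequence $(w_i)\subset B_{Y^*}$ and, in the BAP case, the ranges of all $R_k^*$. Let $Z=B_{W^*}$ with the weak$^*$ topology. It is compact and metrisable, and $B_Y$ is dense in it.

Let $\mathcal C$ be the algebra of functions $g=u(z_1^*,\dots,z_k^*)$, where $u\in C^\infty(\R^k)$ and $z_i^*\in W$. It is dense in $C(Z)$. The gradient $\nabla g$ belongs to $C(Z,W)$, and its supremum norm is the Lipschitz constant of $g$ on $B_Y$.

Call a finite-dimensional normed space $E$ \emph{admissible} if $E=\R$ or $Y$ has the BAP. Put $\Lambda=1$ in the first case and $\Lambda=\sup\|R_k\|$ otherwise.

\begin{lemma}\label{approx}
Let $E$ be admissible and let $G:B_Y\to\eta B_E$ be Lipschitz. There are $G_k\in\mathcal C\otimes E$, with values in $\eta B_E$, such that $\|G_k\|\le2\Lambda\|G\|$ and $G_k\to G$ pointwise on $B_Y$.
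\end{lemma}

\begin{proof}
In the BAP case, extend $G$ to $Y$ by the radial retraction, mollify it on $R_k(Y)$ at scale $1/k$, and compose with $R_k$.

If $E=\R$, let $(y_l)$ be dense in $B_Y$. Choose $m_k$ so that $\max_{i\le m_k}|w_i(y_l-y_{l'})|\ge\|y_l-y_{l'}\|-1/k$ for $l,l'\le k$. The functions
\[
y\mapsto\min_{l\le k}\Big(G(y_l)+\|G\|\max_{i\le m_k}|w_i(y-y_l)|\Big)
\]
are $\|G\|$-Lipschitz and converge to $G$ at each $y_l$, hence on $B_Y$. Truncate them at $\pm\eta$ and mollify in the variables $w_1,\dots,w_{m_k}$.
\end{proof}

\section{Differentiation of operators between free spaces}\label{sdiff}

Throughout this section $X$ and $Y$ are separable, $T:\F(B_X)\to\F(B_Y)$ has norm at most $1$, and $(v_j)$ is a dense sequence in $B_X$. Give $H=[0,1]^{\mathbb N}$ the product Lebesgue measure, and put
\[
x(t)=\sum_j2^{-j}t_jv_j\in B_X,\qquad\partial_j=2^j\frac{\partial}{\partial t_j}.
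\]
For $\phi\in L_1(H)$ consider the functional $m_j(\phi):f\mapsto\int\phi\,\partial_j(f\circ x)\,dt$ on $\Lip(B_X)$. Its norm is at most $\|\phi\|_1$. If $\phi$ and $\partial_j\phi$ are continuous and $\phi$ vanishes for $t_j\in\{0,1\}$, then
\begin{equation}\label{ibp}
m_j(\phi)=-\int\partial_j\phi(t)\,\delta(x(t))\,dt.
\end{equation}
By density, $m_j(\phi)\in\F(B_X)$ for all $\phi$. The formula
\[
\D_j(\phi\otimes g)=\langle g,Tm_j(\phi)\rangle
\]
defines a functional on $L_1(H)\widehat\otimes_\pi\Lip(B_Y)=L_1(H;\Lip(B_Y))$, and
\begin{equation}\label{bound}
|\D_j(\bg)|\le\int\|\bg(t)\|\,dt.
\end{equation}
Bold letters denote maps defined on $H$ whose values are Lipschitz maps on $B_Y$.

Suppose that $\bg$ is continuous and that each $T^*\bg(t)$ is the restriction of a $C^1$ function $f_t$ on $X$. Then
\begin{equation}\label{diag}
\D_j(\bg)=\int(\partial_{v_j}f_t)(x(t))\,dt.
\end{equation}
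This is clear for sums $\sum\chi_l\otimes\bg(t^l)$, where $(\chi_l)$ is a continuous partition of unity on $H$, and such sums approximate $\bg$ uniformly.

Put $\Omega=H\times Z$ and $\mathcal A=C(H)\otimes\mathcal C$, a dense subalgebra of $C(\Omega)$. Elements $\theta\in\mathcal A$ act by pointwise multiplication, and $\|(\theta\bg)(t)\|\le C_\theta\|\bg(t)\|$ when $\bg(t)\in\Lip(B_Y)$.

\begin{definition}
An \emph{$L$-null family} is a sequence of continuous maps $\bG_n:H\to\Lip(B_Y,E)$ such that $\|\bG_n(t)\|\le L$ for all $n,t$, and $\sup_t\|\bG_n(t)(y)\|\to0$ for every $y\in B_Y$.
\end{definition}

\begin{lemma}\label{curl}
Let $(\bg_n)$ and $(\bh_n)$ be scalar null families. Assume that $\partial_j\bg_n$ and $\partial_l\bh_n$ exist, are continuous and coincide. Then $\D_j(\theta\bg_n)-\D_l(\theta\bh_n)\to0$ for every $\theta\in\mathcal A$.
\end{lemma}

\begin{proof}
Put $I(\bg)=\int\langle\bg(t),T\delta(x(t))\rangle\,dt$. If $\bg$ and $\partial_j\bg$ are continuous and $\bg$ vanishes for $t_j\in\{0,1\}$, then $\D_j(\bg)=-I(\partial_j\bg)$. For elementary tensors this is \eqref{ibp}. The general case follows by approximating $\bg$ and $\partial_j\bg$ uniformly, with Bernstein polynomials in $t_j$ and a partition of unity in the other variables.

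By linearity and \eqref{bound}, we may assume that $\theta=\phi\otimes\psi$, where $\phi$ is a smooth function of finitely many coordinates that vanishes when $t_j$ or $t_l$ is $0$ or $1$. Then
\[
\D_j(\theta\bg_n)-\D_l(\theta\bh_n)=-I(\partial_j\phi\,\psi\,\bg_n)+I(\partial_l\phi\,\psi\,\bh_n).
\]
Both terms tend to $0$ by dominated convergence.
\end{proof}

\begin{lemma}\label{rep}
There are a finite Borel measure $\rho$ on $\Omega$ and weak$^*$-measurable maps $\xi_j:\Omega\to W^*$ such that $\int\|\xi_j\|\,d\rho\le1$ and
\[
\D_j(\bg)=\int_\Omega\xi_j(\nabla\bg)\,d\rho\qquad(\bg\in\mathcal A),
\]
where the gradient is taken in the second variable.
\end{lemma}

\begin{proof}
By \eqref{bound}, $|\D_j(\bg)|\le\|\nabla\bg\|_{C(\Omega,W)}$. By the Hahn--Banach theorem and the description of $C(\Omega,W)^*$, the functional $\nabla\bg\mapsto\D_j(\bg)$ is given by a $W^*$-valued measure $\tau_j$ of variation at most $1$. Put $\rho=\sum2^{-j}|\tau_j|$. As $W$ is separable, $\tau_j$ has a weak$^*$-measurable density $\xi_j$ with $|\tau_j|=\|\xi_j\|\rho$. See \cite[Chapter 1]{cm} for both facts.
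\end{proof}

For $A\subset B_Y$ write $[A]_\eta=\{y\in B_Y:\dist(y,A)\le\eta\}$.

\begin{lemma}\label{tight}
For every $j$ and $0<\eta<1$ there is a finite set $A\subset B_Y$, containing $0$, with the following property. If $\phi_l\in C(H)$ satisfy $\sum_l|\phi_l|\le1$, and $h_l$ are $1$-Lipschitz functions vanishing on $[A]_\eta$, then $|\D_j(\sum_l\phi_l\otimes h_l)|\le\eta$.
\end{lemma}

\begin{proof}
Suppose not, and put $A_1=\{0\}$. Given $A_n$, take $\bh_n=\sum\phi_l\otimes h_l$ as in the statement for $A=A_n$, with $\D_j(\bh_n)>\eta$. Note that $|h_l|\le1$.

For a finite set $A'\supset A_n$, truncate each $h_l$ between $-b$ and $b$, where $b=(1-\dist(\cdot,A')/\eta)^+$. The truncations are $1/\eta$-Lipschitz, and they converge pointwise to $h_l$ as $A'$ increases to a dense set. So for some $A'=A_{n+1}$ the inequality $\D_j(\bh_n)>\eta$ survives the truncation. Now $\bh_n(t)$ is $1/\eta$-Lipschitz and vanishes outside $[A_{n+1}]_\eta\setminus[A_n]_\eta$.

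These sets are pairwise disjoint. Lemma \ref{disj} and \eqref{bound} give $n\eta<\D_j(\bh_1+\dots+\bh_n)\le1/\eta$ for all $n$, which is absurd.
\end{proof}

We can now turn an identity on average into a pointwise inequality. An element $U\in W\otimes E$ is an operator $Y\to E$, and it also acts on $W^*$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

\begin{proposition}\label{key}
Let $E$ be admissible, let $(\bG_n)$ be an $E$-valued $L$-null family, and let $u_j\in E$ be not all zero. Assume that there is a linear functional $c$ on $\mathcal A$ with $c(1)=1$ such that
\begin{equation}\label{scalar}
\lim_{\mathcal U}\D_j(\theta\,e^*\bG_n)=c(\theta)\,e^*(u_j)\qquad(j\in\mathbb N,\ \theta\in\mathcal A,\ e^*\in E^*).
\end{equation}
Then there is an integrable $\kappa\ge0$ with $\int\kappa\,d\rho\ge1/(4\Lambda L)$ such that, for almost every $\omega$ and all finite families $e_1^*,\dots,e_N^*\in E^*$,
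\begin{equation}\label{point}
\kappa(\omega)\Big|\sum_je_j^*(u_j)\Big|\le\sup_{U\in W\otimes E,\ \|U\|\le1}\Big|\sum_je_j^*(U\xi_j(\omega))\Big|.
\end{equation}
\end{proposition}

\begin{proof}
Fix $e_1^*,\dots,e_N^*$ and let $s(\omega)$ be the right-hand side of \eqref{point}, an integrable function. We claim that
\begin{equation}\label{claim}
|c(\theta)|\,\Big|\sum_je_j^*(u_j)\Big|\le4\Lambda L\int|\theta|\,s\,d\rho\qquad(\theta\in\mathcal A).
\end{equation}
Fix $\theta$ and write $S(\bG)=\sum_j\D_j(\theta\,e_j^*\bG)$. Let $0<\eta<1$. Below, the constants in $O(\eta)$ depend only on $\theta$, $L$ and the $e_j^*$.

Let $A$ be the union of the sets given by Lemma \ref{tight} for $j\le N$. Fix $n$ so large that all $\bG_n(t)$ map $A$ into $\eta B_E$. They then map $[A]_\eta$ into $(1+L)\eta B_E$. We modify $\bG_n$ in three steps.

First, there are a continuous partition of unity $(\chi_l)$ on $H$ and values $G_l$ of $\bG_n$ such that $\sum\chi_l\otimes G_l$ is uniformly $\eta$-close to $\bG_n$. Replacing $\bG_n$ by this sum changes $S$ by $O(\eta)$.

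Second, let $r$ be the radial retraction of $E$ onto $(1+L)\eta B_E$. The maps $G_l-r\circ G_l$ are $3L$-Lipschitz and vanish on $[A]_\eta$. Expand $\theta$ into elementary tensors and apply Lemma \ref{tight}. It follows that replacing $G_l$ by $r\circ G_l$ changes $S$ by $O(\eta)$.

Third, each $g\mapsto\D_j(\phi\otimes g)$ is weak$^*$ continuous. By Lemma \ref{approx}, we can replace $r\circ G_l$ by a $4\Lambda L$-Lipschitz element of $\mathcal C\otimes E$ with values in $(1+L)\eta B_E$, changing $S$ by at most $\eta$.

Call the result $\bG\in\mathcal A\otimes E$. Its derivative $U(\omega)\in W\otimes E$ in the second variable has norm at most $4\Lambda L$. By Lemma \ref{rep} and the Leibniz rule,
\[
S(\bG)=\int\theta\sum_je_j^*(U\xi_j)\,d\rho+\sum_j\int e_j^*(\bG)\,\xi_j(\nabla\theta)\,d\rho.
\]
The last sum is $O(\eta)$. Hence $|S(\bG_n)|\le4\Lambda L\int|\theta|s\,d\rho+O(\eta)$ for all large $n$, and \eqref{claim} follows.

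Apply \eqref{claim} to a family with $\sum e_j^*(u_j)\neq0$. It shows that $c$ is integration against $k\rho$ for some $k\in L_1(\rho)$, and $\int k\,d\rho=1$. Put $\kappa=|k|/(4\Lambda L)$. Then \eqref{claim} gives \eqref{point} almost everywhere for each family. It remains to use a countable dense set of families and continuity.
\end{proof}

\section{Embeddings of $\F(X)$ into $\F(Y)$}

In this section we prove Theorem \ref{A}. The next result says that, with a fixed probability, each functional on $X$ is realised on a random sequence in $Y^{**}$.

\begin{proposition}\label{random}
Let $X$ and $Y$ be separable and non-zero. Assume that $T:\F(B_X)\to\F(B_Y)$ satisfies $\|\mu\|/\lambda\le\|T\mu\|\le\|\mu\|$. There are $\beta,C_0>0$, depending only on $\lambda$, with the following property. For every sequence $(v_j)$ in $B_X$ there are a probability space and maps $\zeta_j$ from it into $Y^{**}$ such that:
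\begin{enumerate}
\item $\|\zeta_j\|$ is measurable and $\mathbb E\|\zeta_j\|\le C_0$;
\item for each $x^*\in B_{X^*}$ there is an event $B(x^*)$ of probability at least $\beta$ on which $|x^*(\sum a_jv_j)|\le\|\sum a_j\zeta_j\|$ for all finitely supported $(a_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarging the sequence, we may assume that it is dense in $B_X$ and that $\|v_1\|=1$. Take $\rho$ and $\xi_j$ from Lemma \ref{rep}. Define a seminorm on $X^*$, with values in $[0,\infty]$, by
\[
|x^*|_\omega=\sup\Big\{\Big|x^*\Big(\sum a_jv_j\Big)\Big|:\Big\|\sum a_j\xi_j(\omega)\Big\|<1\Big\}.
\]
Rational coefficients suffice, so this is jointly measurable in $\omega$ and $x^*$. We first show that
\begin{equation}\label{wave}
\int\frac{d\rho(\omega)}{|x^*|_\omega}\ge\frac1{16\lambda\|x^*\|}\qquad(x^*\ne0).
\end{equation}

Let $\|x^*\|=1$. By the Hahn--Banach theorem there are $g_n,h_n\in\Lip(B_Y)$ of norm at most $\lambda$ such that, up to constants,
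\[
T^*g_n=\tfrac1n\sin(nx^*),\qquad T^*h_n=\tfrac1n\cos(nx^*).
\]
Along a subsequence, $g_n$ and $h_n$ converge pointwise, and the limits lie in $\ker T^*$. Subtracting the limits, we may assume that $g_n,h_n\to0$ pointwise, with norms at most $2\lambda$. Put $\alpha(t)=x^*(x(t))$ and
\[
\bg_n(t)=\cos(n\alpha(t))\,g_n-\sin(n\alpha(t))\,h_n.
\]
This is a $4\lambda$-null family. Let $\Delta_j(\theta)=\lim_{\mathcal U}\D_j(\theta\bg_n)$.

Since $x^*(v_l)\,\partial_j\bg_n=x^*(v_j)\,\partial_l\bg_n$, Lemma \ref{curl} gives $x^*(v_l)\Delta_j=x^*(v_j)\Delta_l$. So $\Delta_j=x^*(v_j)\,c$ for a linear functional $c$. Moreover $T^*\bg_n(t)=\frac1n\sin(n(x^*-\alpha(t)))$, so \eqref{diag} gives $c(1)=1$. Proposition \ref{key}, with $E=\R$ and $u_j=x^*(v_j)$, yields \eqref{wave}.

Next we find a single density that works for all $x^*$. Put $h=\|\xi_1\|$ and choose $x_0^*\in S_{X^*}$ with $x_0^*(v_1)=1$. Given $x^*\in B_{X^*}$ and $|s|\le1$, let $z_s^*=2x_0^*+sx^*$. Then $\|z_s^*\|\le3$ and $z_s^*(v_1)\ge1$, so $1/|z_s^*|_\omega\le h(\omega)$. Let $R=192\lambda$ and
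\[
B(x^*)=\{\omega:h(\omega)>0,\ h(\omega)|x^*|_\omega\le R^2\}.
\]
Suppose that $h(\omega)>0$ and $\omega\notin B(x^*)$. Since $|s-s'|\,|x^*|_\omega\le|z_s^*|_\omega+|z_{s'}^*|_\omega$ for $s\ne s'$, the set of $s$ with $h(\omega)|z_s^*|_\omega\le R$ has diameter at most $2/R$. Therefore
\[
\frac12\int_{-1}^1\frac{ds}{|z_s^*|_\omega}\le\frac{2h(\omega)}R.
\]
Averaging \eqref{wave} over the $z_s^*$, we get
\[
\frac1{48\lambda}\le\int_{B(x^*)}h\,d\rho+\frac2R,\qquad\text{so}\qquad\int_{B(x^*)}h\,d\rho\ge\beta:=\frac1{96\lambda}.
\]

Take the probability $h\rho/\int h\,d\rho$ on $\{h>0\}$, and recall that $\beta\le\int h\,d\rho\le1$. Let $\zeta_j(\omega)\in Y^{**}$ be any norm-preserving extension of $R^2\xi_j(\omega)/h(\omega)$. Then (1) holds with $C_0=R^2/\beta$. Assertion (2) holds because extending cannot decrease the norm of a linear combination.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
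A failure of (1) or (2) is witnessed in a separable subspace $X_0$ of $X$. The image of $\F(X_0)$ lies in $\F(Y_0)$ for some separable subspace $Y_0$ of $Y$. So we may assume that $X$ and $Y$ are separable and non-zero. By \eqref{kau}, Proposition \ref{random} applies.

(1) Suppose that $Y$ is reflexive and $X$ is not. By James' theorem \cite{jam} there are $\vartheta>0$, $v_j\in B_X$ and $x_i^*\in B_{X^*}$ with $x_i^*(v_j)=\vartheta$ for $i\le j$ and $x_i^*(v_j)=0$ for $i>j$.

With probability at least $\beta$, the point $\omega$ lies in infinitely many $B(x_i^*)$. By Fatou's lemma, $\liminf_j\|\zeta_j\|<\infty$ almost surely. Fix $\omega$ with both properties. For infinitely many $i$, the Hahn--Banach theorem gives $y_i^*\in B_{Y^*}$ with $y_i^*(\zeta_j)=x_i^*(v_j)$ for all $j$.

Let $y^*$ be a weak$^*$ cluster point of the $y_i^*$, and let $\zeta$ be a weak cluster point of a bounded subsequence of $(\zeta_j)$. Then $y_i^*(\zeta)=\vartheta$ for each of these $i$, so $y^*(\zeta)=\vartheta$. But $y^*(\zeta_j)=0$ for each $j$, so $y^*(\zeta)=0$. This is a contradiction.

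(2) Let $x_j=\|x_j\|v_j$, with $v_j\in B_X$ and $\sum_j\|x_j\|^p=1$. Put $z_i=\sum_ja_{ij}x_j$ and $\|z\|^p=\sum\|z_i\|^p$, and assume $z\ne0$. Choose $x_i^*\in B_{X^*}$ with $x_i^*(z_i)=\|z_i\|$.

The random variable $\sum_i\|z_i\|^p1_{B(x_i^*)}$ is at most $\|z\|^p$ and has mean at least $\beta\|z\|^p$. So it is at least $\beta\|z\|^p/2$ with probability at least $\beta/2$. By Markov's inequality we can fix $\omega$ in this event such that also
\[
\sum_j\|x_j\|^p\|\zeta_j\|\le4C_0/\beta.
\]
Let $L=2^{p+3}C_0/\beta^2$ and $J=\{j:\|\zeta_j\|\le L\}$. Then $\sum_{j\notin J}\|x_j\|^p\le2^{-p}\beta/2$. Whenever $\omega\in B(x_i^*)$,
\[
\|z_i\|\le\Big\|\sum_{j\in J}a_{ij}\|x_j\|\zeta_j\Big\|+\Big\|\sum_{j\notin J}a_{ij}x_j\Big\|.
\]
Take the $\ell_p$-norm over these $i$. Since $\|a\|_{p,Y^{**}}=\|a\|_{p,Y}$, we obtain
\[
(\beta/2)^{1/p}\|z\|\le L\|a\|_{p,Y}+\tfrac12(\beta/2)^{1/p}\|a\|_{p,X}.
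\]
The supremum over $(x_j)$ gives $\|a\|_{p,X}\le2(2/\beta)^{1/p}L\,\|a\|_{p,Y}$.
\end{proof}

Note that the last constant depends only on $p$ and on the distortion of the embedding of $\F(B_X)$ into $\F(B_Y)$.

\begin{corollary}\label{props}
Assume that $\F(X)$ is isomorphic to a subspace of $\F(Y)$. If $Y$ has type $p$, is UMD, is superreflexive or is isomorphic to a Hilbert space, then the same holds for $X$.
\end{corollary}

\begin{proof}
Each property says that $\|a\|_{p,\cdot}$ is bounded on a fixed family of matrices, for some $p$. For type $p$ this is the definition. For UMD take the transforms of finite dyadic martingales. Superreflexivity is equivalent to dyadic martingale type $p$ for some $p>1$, that is, to the uniform boundedness of the maps
\[
(f_k)_{k\le n}\mapsto\sum_k\ep_kf_k(\ep_1,\dots,\ep_{k-1})
\]
from the $\ell_p$-sum of the spaces $L_p(\{\pm1\}^{k-1};\cdot)$ into $L_p(\{\pm1\}^n;\cdot)$. See \cite{pis} for these facts.

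Finally, Kwapie\'n \cite{kwa} proved that, for $1<p<\infty$, an estimate $\|a\|_{p,X}\le C\|a\|_{p,\R}$ for all $a$ characterises the isomorphs of subspaces of quotients of $L_p$-spaces. The case $p=2$ gives the last assertion.
\end{proof}

\section{Complemented copies of $\F(B_E)$}

We split the proof of Theorem \ref{B} into its two inequalities. The first needs no assumption on $Y$.

\begin{proposition}\label{upper}
For every Banach space $Y$ and every non-zero finite-dimensional $E$, we have $\gamma(\F(B_E),\F(Y))\le12\,\sigma(E,Y)$.
\end{proposition}

\begin{proof}
Fix $e\in E$ with $\|e\|=3$, and put $\Gamma(z)=\varphi_E(z-e)+\varphi_E(-z-e)$. By Lemmata \ref{disj} and \ref{cut}, $\Gamma:E\to B_E$ is $2$-Lipschitz. Moreover $\Gamma(0)=0$, and $\Gamma(\pm(x+e))=x$ for $x\in B_E$.

Consider first one surjection $U:Y\to E$ with $\|U\|\le1$. By compactness there is a finite-dimensional $Y_0\subset Y$ in which every $v\in E$ has a preimage of norm at most $2|v|_U$. Let $s:E\to Y_0$ be a linear right inverse of $U$. Let $\chi$ be a smooth, compactly supported probability density on $N=Y_0\cap\ker U$, and let $\chi_R$ be its dilation by $R$. For $x\in B_E$ define a probability measure $\mu_x$ by
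\[
\int g\,d\mu_x=\frac12\int_N\big[g(s(x+e)+z)+g(-s(x+e)+z)\big]\chi_R(z)\,dz.
\]
Then $\Gamma U=x$ on the support of $\mu_x$. We claim that, for large $R$,
\begin{equation}\label{folner}
\Big|\int g\,d\mu_x-\int g\,d\mu_{x'}\Big|\le3|x-x'|_U\qquad\text{whenever }\|g\|\le1.
\end{equation}

We may assume that $g$ is smooth on $Y_0$. Fix $x$ and put $G(w)=g(s(x+e)+w)-g(-s(x+e)+w)$. Then $\|G\|\le2$ and $|G|\le8\|s\|$. The derivative of $x\mapsto\int g\,d\mu_x$ in the direction $v$ is $\frac12\int_N\partial_{sv}G\,\chi_R$.

Write $sv=y+z_0$, where $\|y\|\le2|v|_U$ and $z_0\in N$. The contribution of $y$ is at most $2|v|_U$. Integrating by parts, that of $z_0$ is at most $4\|s\|\,\|\partial_{z_0}\chi_R\|_1\le C|v|_U/R$, with $C$ independent of $g$, $x$, $v$ and $R$. This proves \eqref{folner}.

Now let $(U_i,\nu_i)$ satisfy $\sum\nu_i|v|_{U_i}\le\sigma\|v\|$, and build $\mu_x^i$ from $U_i$. All these measures are supported in some ball $rB_Y$. Choose $a_i\in Y$ so that the balls $B(a_i,2r)$ are pairwise disjoint, and put
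\[
F(x)=\sum_i\nu_i\int\delta(a_i+y)\,d\mu_x^i(y),\qquad\psi(y)=\sum_i\Gamma U_i\Big(r\varphi_Y\Big(\frac{y-a_i}r\Big)\Big).
\]
By \eqref{folner}, $F:B_E\to\F(Y)$ is $3\sigma$-Lipschitz. By Lemma \ref{disj}, $\psi:Y\to B_E$ is $4$-Lipschitz. Also $\psi(a_i+y)=x$ for $y$ in the support of $\mu_x^i$. Hence the operators defined by $T\delta(x)=F(x)-F(0)$ and $P\delta(y)=\delta(\psi(y))-\delta(\psi(0))$ satisfy $PT=I$.
\end{proof}

\begin{proposition}\label{lower}
Let $Y\ne\{0\}$ be separable with the BAP, and let $\Lambda=\sup\|R_k\|$. For every non-zero finite-dimensional $E$,
\[
\sigma(E,Y)\le18\Lambda\,\gamma(\F(B_E),\F(B_Y)).
\]
\end{proposition}

\begin{proof}
If $\dim E=1$, then $\sigma(E,Y)=1$. So let $\dim E\ge2$ and $PT=I$, with $\|T\|\le1$ and $\|P\|\le\lambda$. We use Section \ref{sdiff} with $X=E$. For $f\in C_c^\infty(E)$ put
\[
f_{n,t}(x)=2^{-n}f\big(2^n(x-x(t))\big),\qquad\bg_n^f(t)=P^*f_{n,t}.
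\]
We have $\|f_{n,t}\|\le\|f\|$, and $f_{n,t}\to0$ uniformly in $x$ and $t$. Approximating $P\delta(y)$ by finitely supported elements, we see that $(\bg_n^f)$ is a null family. Moreover
\begin{equation}\label{trans}
\partial_j\bg_n^f=-2^n\bg_n^{\partial_{v_j}f}.
\end{equation}
Let $\Delta_j(\theta,f)=\lim_{\mathcal U}\D_j(\theta\bg_n^f)$.

\emph{Step 1: $\Delta_j(\theta,f)$ depends only on $\nabla f(0)$.} If $\nabla f(0)=0$, then $\|\nabla f(z)\|\le C\|z\|$. As $f$ has compact support, $\sum_n\|\nabla f(2^nz)\|$ is bounded uniformly in $z$. So the finite sums $\sum_n\pm f_{n,t}$ have uniformly bounded Lipschitz constants. Hence $\sum_n|\D_j(\theta\bg_n^f)|<\infty$, and $\Delta_j(\theta,f)=0$. By linearity there are vectors $b_j=b_j(\theta)\in E$, linear in $\theta$, with
\[
\Delta_j(\theta,f)=\partial_{b_j}f(0)\qquad(f\in C_c^\infty(E)).
\]

\emph{Step 2: $b_j(\theta)=c(\theta)v_j$ for a scalar $c(\theta)$.} Let $k\in C_c^\infty(E)$. By \eqref{trans} and Lemma \ref{curl}, $\Delta_j(\theta,\partial_{v_l}k)=\Delta_l(\theta,\partial_{v_j}k)$. Taking $k=(e^*)^2$ near $0$, we get
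\[
e^*(b_j)e^*(v_l)=e^*(b_l)e^*(v_j)\qquad(e^*\in E^*,\ j,l\in\mathbb N).
\]
Choose $v_l$ and $v_m$ linearly independent. The identity with $j=m$ shows that $e^*(b_l)=0$ whenever $e^*(v_l)=0\ne e^*(v_m)$. Thus $b_l=c\,v_l$ for some $c$. Then $e^*(v_l)\,e^*(b_j-c\,v_j)=0$ for all $e^*$, so $b_j=c\,v_j$ for all $j$. Since $T^*\bg_n^f(t)=f_{n,t}$ up to a constant, \eqref{diag} gives $c(1)=1$.

\emph{Step 3: a pointwise inequality.} Convolve $\varphi_E$ with an even smooth probability density of small support. This gives a $2$-Lipschitz map $\Phi\in C_c^\infty(E,E)$ that is the identity near $0$. Define $\bG_n$ by $e^*\bG_n=\bg_n^{e^*\Phi}$ for all $e^*\in E^*$. It is an $E$-valued $2\lambda$-null family. By Steps 1 and 2, it satisfies \eqref{scalar} with $u_j=v_j$. Proposition \ref{key} gives $\kappa$ satisfying \eqref{point}, with $\int\kappa\,d\rho\ge1/(8\Lambda\lambda)$.

\emph{Step 4: the surjections.} Choose $N$ so that $v_1,\dots,v_N$ is a $\frac12$-net of $B_E$, and let $(t_j)_{j\le N}$ be a probability vector. Since $\int\sum t_j\|\xi_j\|\,d\rho\le1$, there is $\omega$ satisfying \eqref{point} with $\kappa(\omega)>0$ and
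\[
\sum_jt_jr_j\le8\Lambda\lambda,\qquad\text{where }r_j=\|\xi_j(\omega)\|/\kappa(\omega).
\]
By \eqref{point} and separation in $E^N$, the point $(\kappa(\omega)v_j)_j$ lies in the closure of
\[
\{(U\xi_j(\omega))_j:U\in W\otimes E,\ \|U\|\le1\}.
\]
Recall that $B_Y$ is dense in $Z$. So for $0<\ep\le\frac14$ there are $U:Y\to E$ with $\|U\|\le1$ and $y_j\in r_jB_Y$ with $\|Uy_j-v_j\|\le\ep$.

Put $r=\max r_j$. Every point of $B_E$ is within $\frac34$ of $U(rB_Y)$. Hence $U$ is onto and $|\cdot|_U\le4r\|\cdot\|$. Consequently $|v_j|_U\le r_j+4r\ep$. Letting $\ep\to0$, we conclude that
\[
\inf_U\sum_jt_j|v_j|_U\le8\Lambda\lambda\qquad\text{for every probability vector }(t_j),
\]
where $U$ runs over the surjections of norm at most $1$.

By separation in $\R^N$, some convex combination $|\cdot|=\sum\nu_i|\cdot|_{U_i}$ has $|v_j|\le9\Lambda\lambda$ for all $j\le N$. As the $v_j$ form a $\frac12$-net, $|v|\le18\Lambda\lambda\|v\|$ for all $v\in E$.
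\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The inequalities follow from Propositions \ref{upper} and \ref{lower} together with \eqref{kau}.

Assume that $\gamma(\F(X),\F(Y))=\lambda<\infty$. Every finite-dimensional subspace of $X^*$ has the form $E^*$ for a quotient $E$ of $X$. Since $\sigma(E,X)=1$, Proposition \ref{upper} gives $\gamma(\F(B_E),\F(Y))\le12\lambda$. Hence $\sigma(E,Y)<\sigma:=13K\lambda$. Take $(U_i,\nu_i)$ witnessing this.

Given $e^*\in S_{E^*}$, choose $v\in S_E$ with $e^*(v)=1$. Then $\|U_i^*e^*\|\ge1/|v|_{U_i}$, and Jensen's inequality gives
\begin{equation}\label{dual}
\frac1\sigma\le\sum_i\nu_i\|U_i^*e^*\|\le\Big(\sum_i\nu_i\|U_i^*e^*\|^p\Big)^{1/p}\le1.
\end{equation}
So $E^*$ embeds into $\ell_p(Y^*)$ with distortion at most $\sigma$.
\end{proof}

For the classical spaces the averaging disappears, and both theorems become characterisations at the local level.

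\begin{corollary}
\begin{enumerate}
\item Let $Y$ be $c_0$, $\ell_p$ or $L_p$, with $1\le p<\infty$. Then $\gamma(\F(B_E),\F(Y))$ is equivalent, uniformly in $E$, to the Banach--Mazur distance from $E$ to the quotients of $Y$.
\item Let $1<p<\infty$. The spaces $\F(B_E)$, for finite-dimensional $E\subset X$, embed uniformly into $\F(L_p)$ if and only if $X$ is isomorphic to a subspace of a quotient of an $L_p$-space.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The distance is at least $\sigma(E,Y)$. Conversely, $\ell_q(Y^*)$ is finitely representable in $Y^*$ for some $q<\infty$. So \eqref{dual} embeds $E^*$ into $Y^*$ with distortion at most $2\sigma(E,Y)$. Now use Theorem \ref{B}.

(2) Necessity follows from the uniform constant in Theorem \ref{A}(2) and Kwapie\'n's theorem. Conversely, each $E$ is uniformly isomorphic to a quotient of a finite-dimensional subspace of $L_p$. Apply Proposition \ref{upper} to that subspace.
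\end{proof}

Recall that Pe\l czy\'nski's universal space contains a complemented copy of every separable space with the BAP \cite{pel}. Recall also that $\F(c_0)$ contains every separable Banach space, by \cite{aha,gk}.

\begin{corollary}\label{pel}
If $\F(X)$ is isomorphic to a complemented subspace of $\F(c_0)$, then $X^*$ is crudely finitely representable in $\ell_1$. In particular, $\F(c_0)$ is not isomorphic to Pe\l czy\'nski's universal space.
\end{corollary}

\begin{proof}
Apply Theorem \ref{B} with $p=1$. For the last assertion, $\F(\ell_1)$ has the BAP by \cite{gk}, while $\ell_\infty$ is not crudely finitely representable in $\ell_1$.
\end{proof}

\section{Isomorphisms arising from quotients}

The construction in Proposition \ref{upper} spreads its measures over huge sets, so it cannot be multiplied over infinitely many blocks. To prove Theorem \ref{C} we roll the kernel up into a torus instead.

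\begin{definition}
A finite-dimensional space $E$ is \emph{$C$-covered} by a Banach space $V$ if there are a $C$-Lipschitz map $\psi:V\to E$ and compactly supported probability measures $\mu_x$ on $\psi^{-1}(x)$, for $x\in E$, such that:
\begin{enumerate}
\item $\mu_0$ is the point mass at $0$;
\item any two measures $\mu_x$ and $\mu_{x'}$ have a coupling supported on $\{(w,w'):\|w-w'\|\le C\|x-x'\|\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{product}
If each $E_n$ is $C$-covered by $V_n$, then $\gamma(\F(\sum E_n),\F(\sum V_n))\le C^2$. Here both sums are $c_0$-sums or both are $\ell_p$-sums.
\end{lemma}

\begin{proof}
For finitely supported $x=(x_n)$ put $F(x)=\int\delta(w)\,d(\bigotimes_n\mu_{x_n})(w)$. The product coupling shows that $F$ is $C$-Lipschitz, so it extends to $\sum E_n$. The map $\psi=(\psi_n)$ is $C$-Lipschitz and fixes $0$. Its linearisation sends $F(x)$ to $\delta(x)$.
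\end{proof}

\begin{lemma}\label{cone}
Suppose that $\psi$ and $\mu_x$ are as in the definition, but only for $x\in S_E$, and that these measures are supported in $CB_V$. Then $E$ is $C'$-covered by $\R\oplus_1V$, where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
Multiply $\psi$ by $\min\{1,(C+1-\|\cdot\|)^+\}$. We may then assume that $\psi$ vanishes outside $(C+1)B_V$, and that its supremum and Lipschitz constant are controlled by $C$. Put $\tilde\psi(r,w)=r\psi(w/r)$ for $r>0$, and $\tilde\psi(r,w)=0$ for $r\le0$. This map is $\|\psi\|$-Lipschitz in $w$ and $(\|\psi\|_\infty+(C+1)\|\psi\|)$-Lipschitz in $r$.

For $x\ne0$, let $\tilde\mu_x$ be the image of $\mu_{x/\|x\|}$ under $w\mapsto(\|x\|,\|x\|w)$. Since
\[
\|x\|\,\Big\|\frac{x}{\|x\|}-\frac{x'}{\|x'\|}\Big\|\le2\|x-x'\|,
\]
the given couplings produce couplings at distance at most $(1+3C)\|x-x'\|$. The same bound is immediate when $x=0$.
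\end{proof}

\begin{proposition}\label{covers}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item Every non-zero quotient of $\ell_\infty^N$ is $C$-covered by $C(K)$ for some compact metric space $K$.
\item Every $\ell_\infty^n$ is $C$-covered by $\ell_1^M$ for some $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{cone} it is enough to work on the unit sphere.

(1) Let $Q:\ell_\infty^N\to E$ be a quotient map. Choose a lattice spanning $\ker Q$ whose non-zero points have norm greater than $4$. Let $(\mathbb G,d)$ be the quotient of $\ell_\infty^N$ by this lattice. Balls of radius $1$ in $\mathbb G$ lift isometrically to $\ell_\infty^N$, and $Q$ is defined on $\mathbb G$.

The set $K=\{y\in\mathbb G:\|Qy\|=1\}$ is compact. Through $y\mapsto\min\{d(y,\cdot),1\}$ we identify $(K,\min\{d,1\})$ with a subset of the unit ball of $V=C(K)$. For $x\in S_E$ let $\mu_x$ be the Haar probability on the coset $Q^{-1}(x)\subset K$. Translation by a preimage of $x'-x$ of norm $\|x'-x\|$ gives the required coupling. It remains to extend $Q$ from $K$ to $V$.

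Let $O=\{w\in V:\dist(w,K)<\frac1{20}\}$. For $w\in O$, the set $S_w=\{y\in K:\|w-y\|\le\frac13\}$ has $d$-diameter at most $\frac23$. Choose an isometric lift $y\mapsto\tilde y$ of it to $\ell_\infty^N$, which is unique up to a lattice translation. Define
\[
f(w)=\inf_{y\in S_w}\big(\tilde y+2\|w-y\|\mathbf 1\big),\qquad\psi_0(w)=Qf(w),
\]
where the infimum is taken coordinatewise. Then $\psi_0(w)$ does not depend on the lift. Choose $y_0\in K$ with $\|w-y_0\|<\frac1{20}$. For every $y\in S_w$,
\[
\tilde y+2\|w-y\|\mathbf 1\ge\tilde y_0+\big(\|w-y\|-\|w-y_0\|\big)\mathbf 1.
\]
Hence $\|f(w)-\tilde y_0\|\le2\|w-y_0\|$. So $\psi_0=Q$ on $K$, and $\psi_0$ is bounded by $\frac{11}{10}$.

The same inequality shows that points with $\|w-y\|>\frac14$ do not affect the infimum. Therefore, for $w'\in O$ with $\|w'-w\|<\frac1{12}$, the value $\psi_0(w')$ can be computed from the fixed set $S_w$ and its lift. Thus $\psi_0$ is locally $2$-Lipschitz. The map $\psi=(1-40\dist(\cdot,K))^+\psi_0$, extended by zero, is locally $46$-Lipschitz on $V$, and hence $46$-Lipschitz.

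(2) Let $\mathbb T=\R/4\mathbb Z$ with its quotient metric, and let $N=2^n$. Index the coordinates of $\mathbb T^N$ by $\epsilon\in\{\pm1\}^n$, and give it the metric $d(y,y')=\sum_\epsilon|y_\epsilon-y_\epsilon'|$. The homomorphism
\[
Q:\mathbb T^N\to\mathbb T^n,\qquad Qy=\sum_\epsilon y_\epsilon\,\epsilon,
\]
is $1$-Lipschitz for the maximum metric on $\mathbb T^n$, and $[-1,1]^n$ embeds isometrically into $\mathbb T^n$. The cube is the convex hull of the sign vectors. So each $h\in\R^n$ has a preimage under $Q$ at distance at most $\|h\|_\infty$ from $0$.

We construct $\iota:\mathbb T^N\to\ell_1^{M}$ such that
\begin{equation}\label{trunc}
\|\iota y\|\le3,\qquad\tfrac14\min\{d(y,y'),1\}\le\|\iota y-\iota y'\|\le4\,d(y,y').
\end{equation}
Let $b(y)\in L_1(\mathbb T^N)$ be the normalised indicator function of $y+[0,2)^N$. With $d=d(y,y')$,
\[
\|b(y)-b(y')\|=2\Big(1-\prod_\epsilon\big(1-\tfrac12|y_\epsilon-y'_\epsilon|\big)\Big)\in\big[\tfrac12\min\{d,1\},\,d\big].
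\]
By compactness there is a conditional expectation $\mathcal E$ onto a finite partition with $\|b(y)-\mathcal Eb(y)\|\le1/(8N)$ for all $y$. So $\mathcal Eb$ satisfies the lower bound in \eqref{trunc} when $d\ge1/N$. For $d\le1/N$, the lower bound holds for
\[
a(y)=\tfrac1N\big(\cos(\tfrac\pi2Ny_\epsilon),\,\sin(\tfrac\pi2Ny_\epsilon)\big)_\epsilon\in\ell_1^{2N},
\]
which is $3$-Lipschitz and bounded by $2$. Then $\iota=(\mathcal Eb,a)$ satisfies \eqref{trunc}.

For $x\in S_{\ell_\infty^n}$ let $\mu_x$ be the image under $\iota$ of the Haar probability on $Q^{-1}(x)$. Translations give couplings at distance at most $4\|x-x'\|$. Put $\psi(\iota y)=x$ when $Qy=x\in S_{\ell_\infty^n}$. Since $\|x-x'\|\le\min\{d,2\}$, this map is $8$-Lipschitz by \eqref{trunc}. McShane's theorem extends it, coordinate by coordinate, to all of $\ell_1^M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
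(1) Put $X=(\sum E_n)_{c_0}$. Necessity follows from Corollary \ref{pel}, since $E_n^*\subset X^*$.

Conversely, if the $E_n^*$ embed uniformly into $L_1$, they embed uniformly into finite-dimensional spaces $\ell_1^{N_n}$. So, up to an isomorphism of $X$, each $E_n$ is a quotient of $\ell_\infty^{N_n}$. By Proposition \ref{covers}(1) and Lemma \ref{product}, $\F(X)$ is isomorphic to a complemented subspace of $\F((\sum C(K_n))_{c_0})$.

The space $(\sum C(K_n))_{c_0}$ is a hyperplane of $C(K)$, where $K$ is the one-point compactification of the disjoint union of the $K_n$. Moreover $\F(C(K))\simeq\F(c_0)$ by \cite{df}. So $\F(X)$ is isomorphic to a complemented subspace of $\F(c_0)$. Since $c_0$ is complemented in $X$, the converse also holds, and the decomposition method applies.

(2) The space $X=Y_p\oplus(\sum\ell_\infty^n)_{\ell_p}$ is an $\ell_p$-sum of spaces $\ell_1^n$ and $\ell_\infty^n$. The former are covered by themselves, and the latter are covered as in Proposition \ref{covers}(2). Any $\ell_p$-sum of a sequence of spaces $\ell_1^M$ is isometric to a complemented subspace of $Y_p$. So Lemma \ref{product} shows that $\F(X)$ is isomorphic to a complemented subspace of $\F(Y_p)$. Since $Y_p$ is complemented in $X$, the decomposition method finishes the proof.
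\end{proof}

Two questions are not settled here. We do not know whether the BAP is needed in Theorem \ref{B}. Nor do we know whether $\F(X)\simeq\F(L_p)$ forces $X\simeq L_p$ for $1<p<\infty$, $p\neq2$.

\end{document}
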